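\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\title{H\"older isometric embeddings in linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $0<\alpha<1$, every $C^{2\alpha}$ Riemannian metric on a closed
$n$-manifold is induced by a $C^{1,\alpha}$ embedding into $\R^q$
whenever $q\ge16n/(1-\alpha)$. Such embeddings approximate all strictly
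short ones. The exponent is optimal, and so is the linear order in $n$.
At $\alpha=1$ the Gauss equation forces a quadratic dimension.
The proof uses flat Gram tensors of rank at most $2n$ whose supports
move periodically. They reproduce an arbitrary metric increment on
average, with an error of second order in the period.
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Nash and Kuiper \cite{Nash,Kuiper} embeds each closed
Riemannian $n$-manifold isometrically in $\R^{2n}$ by a $C^1$ map,
whereas $C^2$ maps need a dimension quadratic in $n$. We show that a
linear dimension suffices in every class $C^{1,\alpha}$ with $\alpha<1$.

\begin{theorem}\label{thm:main}
Let $0<\alpha<1$, let $M$ be a closed smooth manifold of dimension
$n\ge2$, and let $g$ be a Riemannian metric of class $C^{2\alpha}$
on $M$. If
\[
 q\ge\frac{16n}{1-\alpha},
\]
there is an embedding $u:M\to\R^q$ of class $C^{1,\alpha}$ with
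$u^*\langle\cdot,\cdot\rangle=g$. Moreover, every strictly short smooth
immersion (embedding) into $\R^q$ is a uniform limit of isometric
$C^{1,\alpha}$ immersions (embeddings).

The exponent $\alpha$ is optimal for $C^{2\alpha}$ metrics in any
target dimension. Some smooth metrics have no local isometric
$C^{1,1}$ immersion into $\R^q$ for any $q<n(n+5)/6$.
\end{theorem}

K\"all\'en \cite{Kallen} embedded $C^\beta$ metrics, $\beta\le2$, with
every exponent $\alpha<\beta/2$, in a dimension at least quadratic in
$n$. The problem of relating the attainable exponent to the codimension
has been studied intensively since; see \cite{Gromov} for a survey and
\cite{CDS,CHI} for codimension one. In $\R^{2n}$, Cao and Sz\'ekelyhidi
\cite{CaoSz} obtain $\alpha<1/(n+2)$ for $n\ge3$. Cao and Inauen
\cite{CaoInauen} reach $\alpha<1/2$ in quadratic codimension.
For the Monge--Amp\`ere system in codimension $k$, Lewicka
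\cite{Lewicka} obtains $\alpha<1/(1+n(n+1)/k)$. All exponents below one
are reached for discs in $\R^4$ in \cite{LewickaDisc}, and locally in
$\R^{n(n+1)/2+1}$ in \cite{CHIL}. We know of no earlier result giving an
exponent above $1/2$ for general metrics in dimension $o(n^2)$.
Our bound is below $n(n+1)/2$ once $n\ge32/(1-\alpha)$, and it includes
the endpoint $\alpha=\beta/2$ for $\beta<2$. For small $n$ the
quadratic bounds are better. We do not know whether the factor
$1/(1-\alpha)$ is necessary.

Our construction has a parallel in Long's smooth local theorem in
dimension four \cite[Section~2]{Long}. The second fundamental form is
dominated by a flat Gram tensor built from weighted point evaluations,
which the Gauss equation does not see. The data enter through a linear
lift, made positive by adding a multiple of that flat seed. In
\cite{Long} the support is fixed, and surjectivity of the Gauss map
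forces it to have quadratic dimension. Here the support moves, and
surjectivity is needed only on average. We use Nash's spirals
\cite{Nash}, K\"all\'en's decomposition by frequency \cite{Kallen}, the
distribution of successive corrugations among different normal
directions \cite{Lewicka}, and tangential integration by parts as in
\cite{CHI}. The separation of supports resembles that for Mikado flows
\cite{DaneriSz}, although our slabs have to cross.

Write $\gamma(u)=du\cdot du$ for the metric induced by a
Euclidean-valued map. The map is strictly short if $g-\gamma(u)$ is
positive definite. The class $C^\beta$ means $C^{0,\beta}$ for
$0<\beta\le1$ and $C^{1,\beta-1}$ for $1<\beta<2$. We fix a finite atlas
and a smooth torsion-free connection $\nabla$ on $M$, and $\|\cdot\|_k$
is the $C^k$ norm. With $\sym$ denoting the symmetric part,
\begin{equation}\label{eq:increment}
 \gamma(u+W)-\gamma(u)
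 =2\sym\nabla(W\cdot du)-2W\cdot\nabla^2u+\gamma(W).
\end{equation}

Normal forms $B_1,\ldots,B_r$ have Gram tensor
$S=\sum_aB_a\otimes B_a$ and curvature
$\mathcal G(S)_{ijkl}=S_{ik,jl}-S_{il,jk}$. We call $S$ flat if
$\mathcal G(S)=0$. For a covector $\xi$ we write $\xi^2=\xi\otimes\xi$.
Every $\xi^{\otimes4}$ is flat.

\section{Moving-support Gram lifts}

Let $d\ge2$ and let $\xi_1,\ldots,\xi_J$ list the covectors $e_a$ and
$e_a+e_b$, $a<b$, of $\R^d$. Their squares form a basis of $\Sym_d$.
Put $\T^d=\R^d/\Z^d$.

\begin{theorem}\label{thm:lifts}
Put $K=d+1$. There are smooth real $1$-periodic functions $\chi_j$ with
$\int_0^1\chi_j^2=1$, and smooth real functions $w_{jc}$ on $\T^d$, for
$1\le j\le J$ and $1\le c\le K$, such that
\begin{equation}\label{eq:pattern}
 \sum_{c=1}^Kw_{jc}(y)^2=\chi_j(\xi_j\cdot y)^2,\qquad
 \supp w_{jc}\cap\supp w_{j'c}=\varnothing\quad(j\ne j').
\end{equation}
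For any positive weights $f_j$, the Gram tensor
$S(y)=\sum_jf_j\chi_j(\xi_j\cdot y)^2\xi_j^{\otimes4}$ is flat, positive
semidefinite and of rank at most $K$, while
\[
 \int_{\T^d}\sum_jf_j\chi_j(\xi_j\cdot y)^2\xi_j^2\,dy=\sum_jf_j\xi_j^2 .
\]
\end{theorem}

\begin{proof}
Let $\Sigma_j$ be the subtorus $\{\xi_j\cdot y\in\Z\}$. By induction on
$j$ we choose a translate $\Sigma_j+t_j$ and cover it by finitely many
compact polyhedral subsets, called cells. Each cell receives a colour
in $\{1,\ldots,K\}$, and two conditions are maintained.
\begin{enumerate}
\item[(a)] Cells of the same colour with different indices $j$ are
disjoint.
\item[(b)] For $r\ge1$, the points lying in at least $r$ cells are
contained in finitely many affine simplices of dimension at most $d-r$.
There are no such points if $r>d$.
\end{enumerate}

Suppose the cells with index below $j$ have been chosen. No $d+1$ of
them have a common point. By compactness there is $\rho>0$ such that
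every set of diameter less than $\rho$ meets at most $d$ of them.
Take a fine affine triangulation of $\Sigma_j$. The closed stars of its
vertices in the barycentric subdivision cover $\Sigma_j$ and have
diameter less than $\rho$. Any $s$ distinct stars are disjoint or meet
in the dual cell of an $(s-1)$-simplex, which has dimension $d-s$.

Two affine subspaces of $\R^d$ either have directions spanning $\R^d$
or become disjoint after almost every translation of one of them.
Thus almost every translate of a simplex of dimension at most $d-s$
meets a given simplex of dimension at most $d-r$ in a polyhedron of
dimension at most $d-r-s$. Choose $t_j$ with this property for the
finitely many pairs involved, and take the translated stars as the new
cells. Then (b) persists. A new cell meets at most $d$ earlier cells,
so some colour is absent from all of those. Give it that colour.
This preserves (a).

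Let $F_{jc}$ be the union of the cells with index $j$ and colour $c$.
For fixed $c$ these compact sets are disjoint, so they have disjoint
open neighbourhoods $O_{jc}$. For small $\tau>0$ the slab
\[
 Z_j=\{y:\operatorname{dist}(\xi_j\cdot(y-t_j),\Z)\le\tau\}
\]
lies in $\bigcup_cO_{jc}$. Choose $\theta_{jc}\in C_c^\infty(O_{jc})$
with $\sum_c\theta_{jc}^2=1$ on $Z_j$. Choose $\chi_j$ supported within
distance $\tau$ of $\xi_j\cdot t_j+\Z$, with $\int_0^1\chi_j^2=1$.
Then $w_{jc}(y)=\theta_{jc}(y)\chi_j(\xi_j\cdot y)$ satisfies
\eqref{eq:pattern}.

At a given point, each index $j$ with $\chi_j(\xi_j\cdot y)\ne0$
occupies a colour of its own. This gives the rank bound. The remaining
assertions are immediate.
\end{proof}

The slabs $Z_j$ in different directions cross one another, and $J$ is
quadratic in $d$. A bound linear in $d$ is possible because a slab may
change colour along its length.

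To see the relation with the Gauss equation, let the weights $f_j$
depend on $y$. The linearized curvature of $F\xi^2$ depends only on the
restriction of $D^2F$ to $\ker\xi$. Hence the linearized curvature of
$f_j\chi_j(\nu\xi_j\cdot y)^2\xi_j^2$ is $\chi_j(\nu\xi_j\cdot y)^2$
times that of $f_j\xi_j^2$. At each point at most $K$ such terms are
present. As $\nu\to\infty$, their sum converges weakly to the
linearized curvature of $\sum_jf_j\xi_j^2$, which is arbitrary.

\section{A two-scale approximate right inverse}

Fix a smooth immersion $\iota:M\to\R^d$ with $d=2n-1$ \cite{Whitney},
and apply Theorem~\ref{thm:lifts}. Thus $K=2n$. Put
\[
 \phi_j=\xi_j\cdot\iota,\qquad g_*=\sum_jd\phi_j^2 .
\]
The tensors $d\phi_j^2$ span $\Sym^2T_x^*M$ at every point. Therefore
$g_*$ is a metric, and there are smooth fibrewise linear forms $\ell_j$
with $H=\sum_j\ell_j(H)\,d\phi_j^2$ for every symmetric tensor $H$.
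We identify $\C^K$ with $\R^{2K}$.

\begin{proposition}\label{prop:inverse}
There are constants $c_0\in(0,1]$ and $C$, depending only on these
fixed data, with the following property. Let $0<\delta'\le\delta\le1$
and $1\le\mu\le\nu\le\lambda$. Let $H$ be a smooth symmetric tensor with
\[
 \|H\|_0\le c_0\delta,\qquad \|H\|_k\le\delta'\mu^k\quad(2\le k\le7).
\]
Then there are a smooth map $z:M\to\C^K$ and a smooth one-form $X$ with
\begin{equation}\label{eq:zX}
 \|z\|_k\le C\sqrt\delta\,\lambda^{k-1},\qquad
 \|X\|_k\le C\delta\nu^{k-1}\qquad(0\le k\le6),
\end{equation}
such that $E=\gamma(z)+2\sym\nabla X-\delta g_*-H$ satisfies
\begin{equation}\label{eq:E}
 \|E\|_k\le C\Bigl(\delta'\frac{\mu^2}{\nu^2}
       +\delta\frac{\nu^2}{\lambda^2}+\frac\delta\nu\Bigr)\nu^k
 \qquad(0\le k\le2).
\end{equation}
\end{proposition}

\begin{proof}
Put $f_j=\delta+\ell_j(H)$, so that $\sum_jf_jd\phi_j^2=\delta g_*+H$.
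For small $c_0$ we have $\delta/2\le f_j\le2\delta$. Interpolation and
the chain rule give
\[
 \|f_j\|_k\le C\delta\mu^k,\qquad
 \|\sqrt{f_j}\|_k\le C\sqrt\delta\,\mu^k\qquad(0\le k\le7).
\]
Since $\delta$ is constant, also
$\|\nabla^2f_j\|_k\le C\delta'\mu^{k+2}$ for $k\le2$. Define
\[
 b_{jc}=\sqrt{f_j}\;w_{jc}(\nu\iota),\qquad
 z_c=\frac1\lambda\sum_jb_{jc}\,e^{\mathrm i\lambda\phi_j}.
\]
Then $\|b_{jc}\|_k\le C\sqrt\delta\,\nu^k$, which gives the bound on
$z$. For fixed $c$ the summands of $z_c$ have disjoint supports, and the
$b_{jc}$ are real. Hence \eqref{eq:pattern} yields the exact identity
\begin{equation}\label{eq:spiral}
 \gamma(z)=\sum_jf_j\,\chi_j(\nu\phi_j)^2\,d\phi_j^2
            +\lambda^{-2}\sum_{j,c}db_{jc}^2 .
\end{equation}

The function $\chi_j^2-1$ has mean zero, so there is a smooth periodic
$\Psi_j$ with $\Psi_j''=\chi_j^2-1$. Evaluate $\Psi_j$ and its
derivatives at $\nu\phi_j$, and set
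\[
 X=-\frac12\sum_j\Bigl(\frac1\nu f_j\Psi_j'\,d\phi_j
                       -\frac1{\nu^2}\Psi_j\,df_j\Bigr).
\]
This satisfies \eqref{eq:zX}. On differentiating, the two terms
containing $\sym(df_j\otimes d\phi_j)$ cancel, and we obtain
\[
 2\sym\nabla X=-\sum_j\Bigl(f_j\Psi_j''\,d\phi_j^2
   +\frac1\nu f_j\Psi_j'\,\nabla^2\phi_j
   -\frac1{\nu^2}\Psi_j\,\nabla^2f_j\Bigr).
\]
Adding \eqref{eq:spiral} leaves
\[
 E=\frac1{\nu^2}\sum_j\Psi_j\nabla^2f_j
   +\frac1{\lambda^2}\sum_{j,c}db_{jc}^2
   -\frac1\nu\sum_jf_j\Psi_j'\,\nabla^2\phi_j .
\]
The three sums give the three terms of \eqref{eq:E}.
\end{proof}

To leading order in $\lambda$, the Hessian of $z$ has Gram tensor
$\lambda^2\sum_jf_j\chi_j(\nu\phi_j)^2d\phi_j^{\otimes4}$. This is the
flat tensor of Theorem~\ref{thm:lifts}, with seed weights $\delta$ and
linear lift $\ell_j(H)$. The error $E$ contains no oscillation at the
carrier frequency $\lambda$. This fact and the square in $\mu^2/\nu^2$
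make it small in $C^\beta$ for every $\beta<2$.

\section{An iteration with cyclic normal blocks}

Fix $0<\alpha<1$ and put
\[
 \beta=2\alpha,\qquad
 m=\Bigl\lfloor\frac{4\alpha}{1-\alpha}\Bigr\rfloor+1,\qquad
 \sigma=m(1-\alpha).
\]
Then $2\beta<\sigma\le1+3\alpha<4$. We use the linear smoothing
operators $P_\mu$, $\mu\ge1$, of Appendix~\ref{app:smoothing}. For
integers $0\le l\le k$ they satisfy
\begin{align}
 \|P_\mu f\|_k&\le C\mu^{k-l}\|f\|_l,&
 \|f-P_\mu f\|_l&\le C\mu^{l-k}\|f\|_k\quad(k\le6),\label{eq:smooth}\\
 \|P_\mu f\|_k&\le C\mu^{k-\beta}\|f\|_{C^\beta}\quad(k\ge2),&
 \|f-P_\mu f\|_0&\le C\mu^{-\beta}\|f\|_{C^\beta}.\label{eq:smooth-holder}
\end{align}

\begin{theorem}\label{thm:iteration}
Let $g$ be a $C^\beta$ metric on $M$ and let $q\ge2n+2Km$. There are
positive constants $\eta,\delta_*,C_*$ with the following property.
Suppose $0<\delta<\delta_*$, and let $u_0:M\to\R^q$ be smooth with
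\[
 \|g-\gamma(u_0)-\delta g_*\|_0\le\eta\delta .
\]
Then for each $\tau>0$ there is $u\in C^{1,\alpha}(M;\R^q)$ with
\[
 \gamma(u)=g,\qquad \|u-u_0\|_0<\tau,\qquad
 \|u-u_0\|_1\le C_*\sqrt\delta .
\]
\end{theorem}

\begin{proof}
We choose, in this order, a small $\epsilon$, a large $L$, a large
$\Lambda$, a small $\delta_*$, and finally a large $\mu_0$. Only $\mu_0$
depends on $\delta$, $u_0$ and $\tau$. The constants $C$ and $C_0$ below
are independent of these five parameters, of $\delta$ and $u_0$, and of
the stage $i$. Put
\[
 \mu_i=\Lambda^i\mu_0,\qquad \nu_i=L\mu_i,\qquad
 \lambda_i=\Lambda\nu_i,\qquad
 \delta_i=(1-\Lambda^{-\beta})\Lambda^{-\beta i}\delta .
\]
Then $\sum_{i\ge0}\delta_i=\delta$, and
$\delta_i=\kappa\mu_{i-1}^{-\beta}$ with
$\kappa=\delta_0(\mu_0/\Lambda)^\beta$. We assume
$\Lambda^\alpha\ge2$ and $\Lambda^{1-\alpha}\ge2$. Thus at each stage
$\sqrt{\delta_i}$ decreases and $\sqrt{\delta_i}\,\lambda_i$ increases by
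a factor of at least two. We also assume $\Lambda\sqrt{\delta_*}\le1$.

Put $A_0=g-\gamma(u_0)-\delta g_*$ and $\eta=\epsilon/2$, so that
$\|A_0\|_0\le\epsilon\delta_0$. For small $\delta_*$ we have
$\frac34g\le\gamma(u_0)\le2g$. The normal bundle of $u_0$ has rank at
least $n+2Km$. It therefore has $2Km$ smooth orthonormal sections, which
we take as the columns of a matrix $N^0$. Choose $\mu_0$ so large that
\begin{equation}\label{eq:start}
 \|A_0\|_{C^\beta}\le\epsilon\kappa,\qquad
 1+\|u_0\|_6+\|N^0\|_6\le\tfrac12\Lambda^{-4}\sqrt{\delta_0}\,\mu_0 .
\end{equation}

We construct smooth maps $u_{i+1}=u_i+W_i$ and tensors
$A_{i+1}=A_i-E_i'-E_i''$. Writing
\[
 H_0=P_{\mu_0}A_0,\qquad
 H_i=P_{\mu_i}A_i-P_{\mu_{i-1}}A_{i-1}\quad(i\ge1),
\]
we shall arrange that
\begin{gather}
 \gamma(u_{i+1})-\gamma(u_i)=\delta_ig_*+H_i+E_i'+E_i'',
   \label{eq:stage}\\
 \|W_i\|_k\le C_0\sqrt{\delta_i}\,\lambda_i^{k-1}\qquad(0\le k\le6),
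   \label{eq:W}\\
 \|E_i'\|_k\le\epsilon\kappa\nu_i^{k-\beta},\qquad
 \|E_i''\|_k\le\epsilon\kappa\lambda_i^{k-\beta}\qquad(k=0,2).
   \label{eq:errors}
\end{gather}
Suppose the stages below $i$ have been constructed.

\smallskip\noindent\emph{The increment.}
If $\|E\|_k\le\epsilon\kappa\rho^{k-\beta}$ for $k=0,2$, then
\eqref{eq:smooth} gives, for $2\le k\le7$,
\[
 \|E-P_\mu E\|_0+\mu^{-k}\|P_\mu E\|_k
 \le C\epsilon\kappa\min\{\rho^{-\beta},\mu^{-2}\rho^{2-\beta}\}.
\]
Since $0<\beta<2$, the sum of these minima over a geometric sequence of
values $\rho$, with ratio at least two, is at most $C\mu^{-\beta}$.
By \eqref{eq:smooth-holder}, \eqref{eq:start} and \eqref{eq:errors}, it
follows that for $l\le i$ and $\mu\ge1$,
\begin{equation}\label{eq:A}
 \|A_l-P_\mu A_l\|_0+\mu^{-k}\|P_\mu A_l\|_k
 \le C\epsilon\kappa\mu^{-\beta}\qquad(2\le k\le7).
\end{equation}
For $i\ge1$ we also have $\|A_i-A_{i-1}\|_0\le2\epsilon\delta_i$, while
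$\|H_0\|_0\le C\|A_0\|_0$. Hence in all cases
\[
 \|H_i\|_0\le C\epsilon\delta_i,\qquad
 \|H_i\|_k\le C\epsilon\kappa\mu_i^{k-\beta}
          =C\epsilon\delta_{i+1}\mu_i^k\quad(2\le k\le7).
\]
Fix $\epsilon$ with $C\epsilon\le c_0$. Apply
Proposition~\ref{prop:inverse} to $H_i$ with parameters
$(\delta_i,\delta_{i+1},\mu_i,\nu_i,\lambda_i)$, and call the results
$z_i,X_i,E_i'$. Because
$\kappa\nu_i^{-\beta}=L^{-\beta}\delta_{i+1}
=(\Lambda L)^{-\beta}\delta_i$, estimate \eqref{eq:E} reads
\begin{equation}\label{eq:first-error}
 \|E_i'\|_k\le C\bigl(L^{\beta-2}+L^\beta\Lambda^{\beta-2}
      +(\Lambda L)^\beta\nu_i^{-1}\bigr)\kappa\nu_i^{k-\beta}.
\end{equation}

\smallskip\noindent\emph{The frames.}
Require $4C_0\le\Lambda^{1-\alpha}$. Summing \eqref{eq:W} and using
\eqref{eq:start}, we get
\begin{equation}\label{eq:u}
 \|u_i\|_k\le\sqrt{\delta_i}\,\lambda_i\lambda_{i-1}^{k-2}
 \qquad(2\le k\le6).
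\end{equation}
Set $\tilde u_i=P_{\lambda_i}u_i$. By \eqref{eq:smooth},
\begin{equation}\label{eq:mollified}
\begin{aligned}
 \|u_i-\tilde u_i\|_k&\le C\Lambda^{-4}\sqrt{\delta_i}\,\lambda_i^{k-1}
   &&(0\le k\le6),\\
 \|\tilde u_i\|_k&\le C\sqrt{\delta_i}\,\lambda_i^{k-1}&&(2\le k\le7).
\end{aligned}
\end{equation}
In particular $\|\tilde u_i-u_0\|_1\le(2C_0+C)\sqrt{\delta_0}$, which is
small when $\delta_*$ is small. Let $\Pi_i$ be the orthogonal projection
onto the normal space of the immersion $\tilde u_i$. Define
\[
 N_i=\Pi_iN^0\bigl((N^0)^T\Pi_iN^0\bigr)^{-1/2},\qquad
 T_iX=d\tilde u_i\bigl(\gamma(\tilde u_i)^{-1}X\bigr).
\]
The columns of $N_i$ are orthonormal and normal to $\tilde u_i$, and
$T_iX\cdot d\tilde u_i=X$ for every one-form $X$. In each chart, $N_i$
and $T_i$ are fixed smooth functions of $(d\tilde u_i,N^0)$, evaluated
on a compact set independent of $u_0$. The chain rule with
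interpolation, \eqref{eq:start} and \eqref{eq:mollified} give
\begin{equation}\label{eq:frames}
 \|N_i\|_0+\|T_i\|_0\le C,\qquad
 \|N_i\|_k+\|T_i\|_k\le C\sqrt{\delta_i}\,\lambda_i^k\quad(1\le k\le6).
\end{equation}

\smallskip\noindent\emph{The displacement.}
Divide the columns of $N_i$ into $m$ blocks of size $2K$, indexed by
residues modulo $m$. Write $N_i^{[l]}$ for the block indexed by the
residue of $l$, and put
\[
 W_i=N_i^{[i]}z_i+T_iX_i .
\]
By \eqref{eq:zX} and \eqref{eq:frames},
$\|T_iX_i\|_k\le C\Lambda\delta_i\lambda_i^{k-1}$ for $k\le6$. Since
$\Lambda\sqrt{\delta_i}\le1$, we obtain \eqref{eq:W} with a constant
that fixes $C_0$. None of the constants in \eqref{eq:zX} and
\eqref{eq:frames} depends on $C_0$. From now on $C$ may depend on it.

Write $F=O_i(a)$ if $\|F\|_k\le Ca\lambda_i^k$ for $0\le k\le2$.
These bounds multiply, and $O_l(a)$ implies $O_i(a)$ for $l\le i$.
The same estimates give
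\begin{equation}\label{eq:leading}
 dW_i=N_i^{[i]}dz_i+O_i(\Lambda\delta_i),\qquad
 \nabla^2W_i=N_i^{[i]}\nabla^2z_i+O_i(\Lambda\delta_i\lambda_i).
\end{equation}
We have $W_i\cdot d\tilde u_i=X_i$. Therefore \eqref{eq:increment} gives
\eqref{eq:stage} with
\begin{align*}
 E_i''={}&2\sym\nabla\bigl(W_i\cdot d(u_i-\tilde u_i)\bigr)
   +\bigl(\gamma(W_i)-\gamma(z_i)\bigr)\\
 &-2\,T_iX_i\cdot\nabla^2u_i-2\,z_i\cdot(N_i^{[i]})^T\nabla^2u_i .
\end{align*}
The first term is $O_i(\Lambda^{-4}\delta_i)$ by \eqref{eq:mollified}.
The second and third are $O_i(\Lambda\delta_i^{3/2})$ by
\eqref{eq:leading} and \eqref{eq:u}.

For the last term, expand $u_i=u_0+\sum_{l<i}W_l$. The initial map and
the stages $l\le i-m$ need no cancellation. Indeed \eqref{eq:start} and
\eqref{eq:W} give
\[
 \nabla^2u_0+\sum_{0\le l\le i-m}\nabla^2W_l
 =O_i\bigl(\Lambda^{-\sigma}\sqrt{\delta_i}\,\lambda_i\bigr).
\]
If $l\ge0$ and $i-m<l<i$, the stages $l$ and $i$ use different blocks,
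so $(N_i^{[i]})^TN_i^{[l]}=0$. By \eqref{eq:W} and \eqref{eq:mollified},
$\|\tilde u_l-\tilde u_i\|_1\le C\sqrt{\delta_l}$. Together with
\eqref{eq:frames}, this gives $N_l-N_i=O_i(\sqrt{\delta_l})$. Hence
$(N_i^{[i]})^TN_l^{[l]}=O_i(\sqrt{\delta_l})$, and \eqref{eq:leading} at
stage $l$ yields
\[
 (N_i^{[i]})^T\nabla^2W_l=O_i(\Lambda\delta_l\lambda_l)
 =O_i(\Lambda^{2m+1}\delta_i\lambda_i).
\]
Multiply these two bounds by $z_i=O_i(\sqrt{\delta_i}/\lambda_i)$ and
recall that $\sigma<4$. We find
$E_i''=O_i(\Lambda^{-\sigma}\delta_i+\Lambda^{2m+1}\delta_i^{3/2})$.
Since $\kappa\lambda_i^{-\beta}=(\Lambda^2L)^{-\beta}\delta_i$, this is
\begin{equation}\label{eq:second-error}
 \|E_i''\|_k\le CL^\beta\bigl(\Lambda^{2\beta-\sigma}
   +\Lambda^{2\beta+2m+1}\sqrt{\delta_*}\bigr)\kappa\lambda_i^{k-\beta}.
\end{equation}
Now $\beta<2$ and $2\beta<\sigma$. Choosing $L$, then $\Lambda$, then
$\delta_*$, and then $\mu_0$ makes the coefficients in
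\eqref{eq:first-error} and \eqref{eq:second-error} at most $\epsilon$
for all $i$. This proves \eqref{eq:errors} and completes the stage.

\smallskip\noindent\emph{Convergence.}
By \eqref{eq:W}, the maps $u_i$ converge in $C^1$ to a map $u$ with
\[
 \|u-u_0\|_1\le2C_0\sqrt\delta,\qquad
 \|u-u_0\|_0\le2C_0\sqrt\delta/\mu_0 .
\]
The second quantity is less than $\tau$ for large $\mu_0$. There is a
number $b$, independent of $i$, with
$\sqrt{\delta_i}=b\lambda_i^{-\alpha}$. For two points at distance $r$
in a chart, the values of $d(u-u_0)$ therefore differ by at most
\[
 Cb\sum_i\min\{\lambda_i^{-\alpha},r\lambda_i^{1-\alpha}\}
 \le Cb\,r^\alpha .
\]
Thus $u\in C^{1,\alpha}$. Finally, summing \eqref{eq:stage} gives
\[
 g-\gamma(u_{i+1})=\sum_{l>i}\delta_l\,g_*
   +(A_i-P_{\mu_i}A_i)-E_i'-E_i'' .
\]
The right side tends to zero uniformly by \eqref{eq:A} and
\eqref{eq:errors}. Hence $\gamma(u)=g$.
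\end{proof}

\section{Geometric consequences}

\subsection{Approximation of short maps}
Since $K=2n$ and $m\le4/(1-\alpha)-3$, we have
\[
 2n+2Km=2n+4nm<\frac{16n}{1-\alpha}.
\]
So Theorem~\ref{thm:iteration} applies in the dimensions of
Theorem~\ref{thm:main}. Let $f:M\to\R^q$ be a strictly short smooth
immersion or embedding. A strictly short embedding exists by Whitney's
theorem and scaling. Take $\delta<\delta_*$ so small that $f$ is still
strictly short for the metric $g-\delta g_*$. Nash's theorem
\cite{Nash}, valid for continuous metrics in codimension at least two,
approximates $f$ uniformly by $C^1$ immersions, respectively embeddings,
that induce $g-\delta g_*$. A smooth $C^1$ approximation $u_0$ of such a
map satisfies the hypothesis of Theorem~\ref{thm:iteration}. The
resulting isometric immersion $u$ is as close to $f$ as we wish.

If $f$ is an embedding, then so is $u_0$. For small $\delta$ the map
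$u-u_0$ is $\frac14$-Lipschitz for $g$, and $\gamma(u_0)\ge\frac34g$.
There is $r_0>0$, depending on $u_0$, such that
$|u_0(x)-u_0(y)|\ge\frac12\operatorname{dist}_g(x,y)$ whenever
$\operatorname{dist}_g(x,y)\le r_0$. Hence $u$ separates distinct points
at distance at most $r_0$. On the remaining pairs $|u_0(x)-u_0(y)|$ has
a positive minimum, and a small $\tau$ makes $u$ separate them too.
This proves the existence and approximation statements of
Theorem~\ref{thm:main}.

\subsection{Smooth metrics}
A smooth metric belongs to $C^{2\alpha}$ for every $\alpha<1$. Thus for
$q>16n$ every closed smooth Riemannian $n$-manifold has an isometric
embedding into $\R^q$ of class
\[
 C^{1,\alpha},\qquad \alpha=1-\frac{16n}q .
\]
For example, $\R^{49n}$ gives an exponent above $2/3$, and any dimension
$q(n)$ with $q(n)/n\to\infty$ gives exponents tending to one. The same
existence statement holds for compact manifolds with boundary, by
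extending the metric to the double.

\subsection{Optimality of the exponent}
This obstruction goes back to K\"all\'en \cite{Kallen}. The following
short argument uses the test from \cite[Section~5.2]{Long}. Near
$0\in\R^n$ take the $C^{2\alpha}$ metric
\[
 g=I+|x_1|^{2\alpha}dx_2^2 .
\]
Suppose it is induced by a $C^{1,\alpha'}$ map $u$ with
$\alpha<\alpha'\le1$. Let $v$ be $u$ minus its affine Taylor polynomial
at zero. Then $|dv|\le C|x|^{\alpha'}$ and
\[
 g-I=2\sym\partial\bigl(v\cdot du(0)\bigr)+\gamma(v).
\]
The operator
$h\mapsto\partial_{11}h_{22}+\partial_{22}h_{11}-2\partial_{12}h_{12}$
annihilates symmetric gradients. Choose $\varphi\in C_c^\infty(\R^n)$
with $\int|x_1|^{2\alpha}\partial_{11}\varphi\ne0$. Applying the operator
and testing against $\varphi(x/r)$ gives
$r^{2\alpha+n-2}\le Cr^{2\alpha'+n-2}$, which fails as $r\to0$.
The argument does not depend on the target dimension.

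\subsection{Optimality of the dimension}
Every immersion has $q\ge n$, so the linear order in
Theorem~\ref{thm:main} cannot be lowered. It remains to prove the
assertion at $\alpha=1$, which is the classical count for the Gauss
equation.

Let $u$ be a local $C^{1,1}$ immersion of codimension $r$ inducing a
smooth metric. Its mollifications converge locally in $C^1$ and in
$W^{2,2}$. The coordinate expression for the curvature tensor is the sum
of a constant-coefficient linear expression in $\partial^2\gamma$ and a
term quadratic in $\partial\gamma$. The Gauss equation thus passes to
the limit in distributions and holds almost everywhere.

The curvature tensors produced by $r$ normal forms make up a
semialgebraic set of dimension at most $rn(n+1)/2$. The space of
algebraic curvature tensors has dimension $n^2(n^2-1)/12$. For the
largest integer $r<n(n-1)/6$, choose a tensor outside the closure of
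that set, and a smooth metric having it as curvature at a point. The
curvature remains outside the closure nearby. Hence no neighbourhood of
the point has an isometric $C^{1,1}$ immersion into $\R^q$ with
$q<n+n(n-1)/6=n(n+5)/6$. This completes the proof of
Theorem~\ref{thm:main}.

\appendix

\section{Smoothing operators}\label{app:smoothing}

Choose a partition of unity $\psi_a$ subordinate to the fixed atlas.
Let $\varphi\in C_c^\infty(\R^n)$ have integral one, vanishing moments
of orders one to five, and sufficiently small support. Put
$\varphi_\mu(x)=\mu^n\varphi(\mu x)$ and
\[
 P_\mu f=\sum_a\varphi_\mu*(\psi_af),
\]
where each convolution is taken componentwise in its own chart. This
defines $P_\mu$ on maps and on symmetric tensors for $\mu\ge1$.

The first estimate in \eqref{eq:smooth} follows by placing derivatives
on the kernel. The second estimates in \eqref{eq:smooth} and
\eqref{eq:smooth-holder} follow from Taylor's formula and the moment
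conditions. Derivatives of $\varphi$ of order at least two annihilate
affine functions. Subtracting the Taylor polynomial of degree less than
$\beta$ therefore gives the first estimate in \eqref{eq:smooth-holder}.

\section*{Declaration of AI use}
This manuscript was written by an AI model.

\end{document}
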